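\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\operatorname{ex}}

\title[Conjugacy in Stein groups]{Conjugacy in Stein groups:\\ an undecidability theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The \emph{Stein groups} are finitely presented groups of piecewise linear maps of the circle which generalize Thompson's groups $T$ and $V$ by allowing slopes in a group generated by several integers. We prove that their \emph{conjugacy problem} is unsolvable whenever the slope group is not cyclic. Together with Higman's solution in the cyclic case, this determines exactly which Stein groups of type $V$ have a solvable conjugacy problem. In fact a single conjugacy class is already non-recursive, and this can be seen among homeomorphisms which all have the same quadratic irrational rotation number. The proof is based on \emph{renormalization}, performed alternately in two presentations of one action of $\Z^2$ on the line. We construct maps whose successive renormalizations follow the run of a counter machine, in such a way that two break points lie on the same orbit exactly when the machine halts.
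\end{abstract}

\maketitle

\section{Introduction}

We show that conjugacy cannot be decided in Stein's generalizations of Thompson's groups $T$ and $V$. We begin with a short form of the result and discuss its context afterwards.

Fix integers $n_1,\dots,n_k\ge2$ and $\ell\ge1$. Let $\Lambda=\langle n_1,\dots,n_k\rangle<\R_{>0}$ and $A=\Z[1/(n_1\cdots n_k)]$. The group $V_\ell(n_1,\dots,n_k)$ consists of the right-continuous bijections of $\R/\ell\Z$ which preserve $A/\ell\Z$ and are piecewise linear, with finitely many pieces, slopes in $\Lambda$ and break points in $A$. The homeomorphisms in it form the subgroup $T_\ell(n_1,\dots,n_k)$. Stein \cite{Stein} proved that both groups are finitely presented. Their word problem is solved by composing the maps.

\begin{theorem}\label{thm:short}
Suppose that $\Lambda$ is not cyclic. Then each of the groups $T_\ell(n_1,\dots,n_k)$ and $V_\ell(n_1,\dots,n_k)$ contains an element $g$ such that no algorithm decides whether a given word in the generators represents a conjugate of $g$. In particular, these groups have unsolvable conjugacy problem.
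\end{theorem}

The simplest case is the group $T_{2,3}=T_1(2,3)$. If $\Lambda$ is cyclic, then $V_\ell(n_1,\dots,n_k)$ is a Higman--Thompson group, whose conjugacy problem is solvable \cite{Higman,BDR}. This gives a complete answer for the groups of type $V$.

\begin{corollary}
The conjugacy problem in $V_\ell(n_1,\dots,n_k)$ is solvable if and only if $\Lambda$ is cyclic.
\end{corollary}

In \S\ref{sec:thompson} we recall what is known about conjugacy in groups of this family, and in \S\ref{sec:stein} how the dynamics changes when a second slope is allowed. The precise form of our result is in \S\ref{sec:results}.

\subsection{Conjugacy in Thompson-like groups}\label{sec:thompson}
The conjugacy problem for $V$ and the Higman--Thompson groups was solved by Higman \cite{Higman}, whose algorithm was completed by Barker, Duncan and Robertson \cite{BDR}. Guba and Sapir \cite{GubaSapir} solved it for $F$, and Belk and Matucci \cite{BM} gave one method for $F$, $T$ and $V$. Kassabov and Matucci \cite{KM} solved it for the Bieri--Strebel groups \cite{BS} of the \emph{interval}, under computability assumptions on slopes and break points. Their slope groups need not be cyclic.

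Unsolvability is known for other relatives of Thompson's groups. Scott \cite{Scott} constructed a finitely presented simple example, and Burillo, Matucci and Ventura \cite{BMV} constructed extensions of $F$. In both cases an undecidable problem is built into the definition of the group. The results closest to ours concern the Brin--Thompson group $2V$. Belk and Bleak \cite{BB} proved that its torsion problem is unsolvable, and Salo \cite{Salo1,Salo2} did the same for conjugacy. Their proofs rely on the two coordinates of the Cantor square, which hold the two halves of the tape of a Turing machine. The classical simulation of Turing machines by piecewise affine maps uses two dimensions in the same way \cite{KCG}.

\subsection{Stein groups and rotation numbers}\label{sec:stein}
Every element of $T$ has a periodic point, by a theorem of Ghys and Sergiescu \cite{GS}, and the same holds for all cyclic $\Lambda$ \cite{Calegari,Liousse}. Liousse \cite{Liousse} showed that irrational rotation numbers appear in Stein groups with non-cyclic $\Lambda$. Belk, Hyde and Moore \cite{BHM} found an element of $T_{2,3}$ with rotation number $\sqrt2-1$, by observing that it is periodic under renormalization. Such elements have no periodic points from which one could start to build a conjugacy. As far as we know, the conjugacy problem was open for every Stein group of type $T$ or $V$ with non-cyclic slope group.

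\subsection{Our results on piecewise linear conjugacy}\label{sec:results}
Call a bijection of the circle \emph{piecewise $C^1$} if the circle is a finite union of arcs $[a,a')$, on each of which the bijection extends to an orientation-preserving $C^1$ diffeomorphism of $[a,a']$. Fix a counter machine whose set of halting inputs $m\in\mathbb N$ is not recursive.

\begin{theorem}\label{thm:main}
Let $n_1,n_2\ge2$ be multiplicatively independent and let $\ell\ge1$. There is a computable sequence $(g_m)_{m\in\mathbb N}$ in $T_\ell(n_1,n_2)$ with the following properties.
\begin{enumerate}
\item All the $g_m$ have the same rotation number, a quadratic irrational.
\item If the machine halts on $m$ and on $m'$, then $g_m$ and $g_{m'}$ are conjugate in $T_\ell(n_1,n_2)$.
\item If the machine halts on $m$ but not on $m'$, then no piecewise $C^1$ bijection conjugates $g_m$ to $g_{m'}$.
\end{enumerate}
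\end{theorem}

By Denjoy's theorem for piecewise linear maps \cite{Herman}, all the $g_m$ are topologically conjugate to one rotation. The undecidability is thus invisible in the topological dynamics.

Theorem \ref{thm:short} follows at once. If $\Lambda$ is not cyclic, we may assume that $n_1$ and $n_2$ are independent. Take $g=g_{m_0}$ for a halting input $m_0$. A word representing $g_m$ can be found by enumeration, and $g_m$ is conjugate to $g$ exactly when the machine halts on $m$. The same argument applies to any finitely generated group of piecewise $C^1$ bijections containing $T_\ell(n_1,n_2)$.

\subsection{Structure and outline of the paper}
In our construction the computation is carried by the lengths of the intervals of a map, and it advances when the map is renormalized.

After some background in \S\ref{sec:background}, we build circle maps from \emph{grid diagrams} in \S\ref{sec:grid}. These are versions, on a torus and with dilations at the crossings, of the constructions of Thurston, Veech and Penner from two transverse families of curves \cite{Thurston,Veech,Penner}; see \cite{DFG} for dilation surfaces in general. We renormalize in two half-steps, each performed in its own presentation. This technique is used for commuting pairs in \cite{ORSS} and for dual Bouw--M\"oller surfaces in \cite{DPU}. Here it leads to a recurrence
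\begin{equation}\label{eq:rec}
v(t-1)=\mathsf d(t)\,P\,v(t)+v(t+1),
\end{equation}
where $P$ is a fixed positive matrix and $\mathsf d(t)$ is a diagonal matrix of non-negative integers. In \S\ref{sec:slopes} we show that $P$ can be prescribed almost freely. This is the only place where two independent slopes are needed.

In \S\ref{sec:delay} we encode a counter machine by three numbers which evolve linearly. In \S\ref{sec:channels}, the main part of the proof, we turn this encoding into a solution of \eqref{eq:rec}. Theorem \ref{thm:main} is proved in \S\ref{sec:proof}.

\section{Background}\label{sec:background}

From now on $n_1,n_2$ are as in Theorem \ref{thm:main}, and
\[
\Lambda=\langle n_1,n_2\rangle,\qquad n=n_1n_2,\qquad A=\Z[1/n],\qquad D=(n-1)(n^2-1).
\]
Divisibility and congruences of numbers refer to the ring $A$. Note that $D$ is coprime to $n$ and that $12$ divides $D$ in $A$.

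\subsection{Admissible maps and jumps}
An orientation-preserving homeomorphism between intervals, lines or circles of length in $A$ is \emph{admissible} if it maps the points of $A$ onto the points of $A$ and is piecewise linear, with slopes in $\Lambda$ and a discrete set of break points in $A$.

\begin{lemma}\label{lem:length}
If $\ell'\in A$ is positive and $\ell'\equiv\ell\pmod{n-1}$, one can compute an admissible homeomorphism $\R/\ell'\Z\to\R/\ell\Z$.
\end{lemma}

\begin{proof}
This is a case of a criterion of Bieri and Strebel \cite{BS}. Cut both circles into arcs of length $n^{-k}$, for a large $k$. The numbers of arcs are congruent modulo $n-1$. Cutting an arc into $n$ equal parts adds $n-1$ arcs, so we can make the numbers equal and then match the arcs linearly.
\end{proof}

The \emph{jump} of a piecewise $C^1$ homeomorphism $g$ at $p$ is $J_g(p)=g'(p^+)/g'(p^-)$. An orbit of $g$ is \emph{singular} if the product of the jumps along it is not $1$. These products are classical invariants \cite{Minakawa,Liousse}.

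\begin{lemma}\label{lem:jumps}
Let $g,\bar g$ be piecewise linear circle homeomorphisms without periodic points. If a piecewise $C^1$ bijection $k$ satisfies $kg=\bar gk$, then $g$ and $\bar g$ have the same number of singular orbits.
\end{lemma}

\begin{proof}
The set of discontinuities of $k$ is finite and $g$-invariant, so it is empty. The chain rule gives $J_{\bar g}(kp)=J_g(p)J_k(gp)/J_k(p)$. The factors $J_k$ cancel along an orbit, since all but finitely many equal $1$.
\end{proof}

\subsection{Counter machines}\label{sec:machines}
By Minsky's theorem \cite{Minsky}, there is a machine with two counters for which the set of $m$ such that it halts from the counter values $(m,0)$ is not recursive. We use the following normal form. There are a finite set of states $\Theta$, a function $\iota\colon\Theta\to\{-1,0,1\}$ and an initial state $\vartheta_0$. The run on input $m$ is given by
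\[
C_0=m,\qquad C_1=0,\qquad C_{k+2}=C_k+\iota(\vartheta_k),
\]
where $\vartheta_{k+1}$ is determined by $\vartheta_k$ and by whether $C_k=0$. Thus the two counters are visited in turn. Any two-counter machine takes this form after idle steps are inserted, and we test before each decrement so that $C_k\ge0$.

We also make the machine empty its counters before it halts. \emph{Halting} then means entering, at some step $k\ge2$ with $C_k=C_{k+1}=0$, a state $\vartheta_\infty$ which is never left and has $\iota(\vartheta_\infty)=0$.

\section{Circle maps via grid diagrams}\label{sec:grid}

\subsection{Grid diagrams and their two presentations}
A \emph{grid diagram} is an array $(s_{ij})_{i,j\in\Z}$ of elements of $\Lambda$ which has a period $L$ in each index. We regard $i$ as a column and $j$ as a row. \emph{Weights} are $L$-periodic sequences $x=(x_j)$ and $y=(y_i)$ of non-negative elements of $A$, neither of them identically zero. With sums taken over one period, put
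\[
|x|=\sum_jx_j,\qquad |y|=\sum_iy_i,\qquad c_j=\sum_is_{ij}y_i,\qquad c'_i=\sum_js_{ij}^{-1}x_j .
\]

The crossing $(i,j)$ has a west side $X_{ij}$, which is a copy of $[0,x_j)$, and a south side $Y_{ij}$, which is a copy of $[0,y_i)$. Its east and north sides are $X_{i+1,j}$ and $Y_{i,j+1}$. Define a bijection $F$ of the disjoint union of all these intervals as follows. Put $z=\xi$ if $\xi\in X_{ij}$, and $z=x_j+s_{ij}\xi$ if $\xi\in Y_{ij}$. Then
\[
F(\xi)=\begin{cases} z/s_{ij}\in Y_{i,j+1}&\text{if } z<s_{ij}y_i,\\ z-s_{ij}y_i\in X_{i+1,j}&\text{otherwise.}\end{cases}
\]
So $F$ maps the west side followed by the south side admissibly onto the north side followed by the east side. We call the orbits of $F$ \emph{leaves}.

After $L$ steps within row $j$ the coordinate of a point has changed by $c_j>0$, and after $L$ steps within column $i$ it has changed by $c'_i>0$. Hence a leaf spends only finitely many steps in any row or column. It therefore meets each of the sets
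\[
\bY_j=\bigsqcup_iY_{ij},\qquad \bX_i=\bigsqcup_jX_{ij}
\]
exactly once. We identify $\bY_j$ with $\R$ by placing its intervals in order of increasing $i$, with $Y_{0j}$ starting at $0$. We identify $\bX_i$ with $\R$ by placing its intervals in order of decreasing $j$, with $X_{i,-1}$ starting at $0$.

Let $h_j$ and $k_i$ be the admissible homeomorphisms of $\R$ which fix $0$ and have slope $s_{ij}$ on $Y_{ij}$ and slope $s_{ij}^{-1}$ on $X_{ij}$, respectively. The formula for $F$ shows that following the leaves across a row or a column gives the maps
\begin{equation}\label{eq:hol}
\bY_j\to\bY_{j+1},\quad \xi\mapsto h_j^{-1}\bigl(h_j(\xi)+x_j\bigr);\qquad
\bX_i\to\bX_{i+1},\quad \xi\mapsto k_i^{-1}\bigl(k_i(\xi)-y_i\bigr).
\end{equation}

Both $\bX_0$ and $\bY_0$ parametrize the set of leaves. We call them its two \emph{presentations}.

\begin{lemma}\label{lem:change}
The change of presentation $\bX_0\to\bY_0$ is admissible.
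\end{lemma}

\begin{proof}
Consider a square of crossings. Following the leaves maps its west and south sides onto its north and east sides. This map is admissible, because it is obtained by passing the crossings one at a time. Take the square $0\le i<R$, $-R\le j<0$. Given $\xi\ge0$ in $\bX_0$, the leaf through $\xi$ exits by the north side when $R$ is large. The map of the square then agrees with the change of presentation on $[0,\xi]$. For negative coordinates use the squares $-R\le i<0$, $0\le j<R$.
\end{proof}

Let $E$ and $G$ be the commuting permutations of the set of leaves given by shifting the grid by $L$ to the east and to the south. In the presentation $\bY_0$, the map $E$ is the translation by $|y|$, and $G$ is the map $\bY_0\to\bY_L$ given by \eqref{eq:hol}. In the presentation $\bX_0$, the map $G$ is the translation by $|x|$, and $E$ is the inverse of $\bX_0\to\bX_L$.

\begin{definition}
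The \emph{circle map} $g_{x,y}$ is the admissible homeomorphism of $\R/|y|\Z$ induced by $G$ on $\bY_0$.
\end{definition}

\subsection{Renormalization}
\begin{example}
If $L=1$ and $s_{ij}=1$, then $g_{x,y}$ is the rotation by $x$ of a circle of length $y$. It is renormalized by the Euclidean algorithm: subtract $y$ from $x$ several times, then $x$ from $y$, and so on.
\end{example}

In general, a \emph{row move} replaces $x_j$ by $x_j-c_j$, for one class $j$ modulo $L$. A \emph{column move} replaces $y_i$ by $y_i-c'_i$, for one class $i$. A move is allowed if the result is again a pair of weights. An \emph{expansion} of $(x,y)$ of \emph{type} $(a_1,a_2,\dots)$ is an infinite sequence of allowed moves made in stages: $a_1\ge1$ row moves, then $a_2\ge1$ column moves, then $a_3\ge 1$ row moves, and so on.

We have $h_j(\xi+|y|)=h_j(\xi)+c_j$. So a row move composes the map \eqref{eq:hol} of that row with the translation by $-|y|$, and does not affect the maps of the other rows. Similarly, a column move composes the map of that column with the translation by $|x|$. Therefore
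\begin{equation}\label{eq:moves}
\begin{aligned}
&\text{a row move replaces $(E,G)$ by $(E,E^{-1}G)$ in the presentation $\bY_0$;}\\
&\text{a column move replaces $(E,G)$ by $(G^{-1}E,G)$ in the presentation $\bX_0$.}
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:renorm}
Let $(x,y)$ have an expansion of type $(a_1,a_2,\dots)$.
\begin{enumerate}
\item The rotation number of $g_{x,y}$ is the continued fraction $[0;a_2,a_3,\dots]$.
\item Let $(\bar x,\bar y)$ have an expansion of the same type on the same diagram. If the two expansions have equal weights at the end of some stage, then $g_{x,y}$ and $g_{\bar x,\bar y}$ are conjugate by an admissible homeomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
Both $E$ and $G$ move every leaf forward, since each is a positive translation in one presentation. Let $\rho=\lim_{k\to\infty} i_k/k$, where $E^{i_k}\xi\le G^k\xi<E^{i_k+1}\xi$. Then $0<\rho<\infty$, the number $\rho$ does not depend on the presentation, and modulo $1$ it is the rotation number. By \eqref{eq:moves}, a row move subtracts $1$ from $\rho$ and a column move subtracts $1$ from $1/\rho$. As $\rho$ stays positive, its initial value is $[a_1;a_2,a_3,\dots]$.

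By \eqref{eq:moves} and Lemma \ref{lem:change}, the action of $\Z^2$ at the end of a stage is admissibly conjugate to the initial action, up to a change of basis of $\Z^2$ which depends only on the type. In the situation of (2), the two initial pairs $(E,G)$ are therefore admissibly conjugate. The conjugacy descends to the circles.
\end{proof}

\subsection{Singular orbits}
For $p=(i,j)$ put
\[
\kappa_p=\frac{s_{ij}\,s_{i-1,j-1}}{s_{i-1,j}\,s_{i,j-1}} .
\]
Let $\Sigma\subset(\Z/L\Z)^2$ be the set of classes $p$ with $\kappa_p\ne1$.

\begin{proposition}\label{prop:singular}
Let $(x,y)$ be positive weights with an expansion.
\begin{enumerate}
\item If all weights stay positive, and every row is moved in every stage of row moves, then $g_{x,y}$ has exactly $|\Sigma|$ singular orbits.
\item Suppose that, after finitely many moves during which all weights stay positive, we have $x_j\in c_j\Z$ for $j_0\le j<j_1$. If $(i,j_0)$ and $(i,j_1)$ are distinct elements of $\Sigma$ for some $i$, then $g_{x,y}$ has fewer than $|\Sigma|$ singular orbits.
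\end{enumerate}
\end{proposition}

\begin{proof}
The map $g_{x,y}$ has no periodic point, by Proposition \ref{prop:renorm}. Its orbits correspond to the leaves modulo shifts by $L\Z^2$. Let $o_p$ be the point $0$ of $Y_p$. Compute the product of the jumps along an orbit using \eqref{eq:hol}. The point $\xi$ at which the leaf meets $\bY_j$ contributes $J_{h_j}(\xi)/J_{h_{j-1}}(\xi)$. This is $\kappa_p$ if $\xi=o_p$, and $1$ if $\xi$ is not of this form. So the product equals $\prod\kappa_p$, taken over the points $o_p$ of the leaf.

Call a segment of a leaf from $o_p$ to $o_{p'}$, with $p\neq p'$, a \emph{connection}. For positive weights, $o_p$ is the image under $F$ of the point $0$ of $X_{p-(0,1)}$. Hence a connection can equally be read between the lines $\bY_j$ or between the lines $\bX_i$, and both coordinates of $p'-p$ are positive.

Consider a move between positive weights. If it is a row move, read connections between the lines $\bY_j$. The maps between these lines change only by translations by multiples of $|y|$. So connections before and after the move correspond to each other, with $p'$ replaced by $p'-(kL,0)$, where $k$ is the number of moved rows that the connection crosses. For a column move, the same argument with the lines $\bX_i$ replaces $p'$ by $p'-(0,kL)$.

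In case (1), every stage of row moves would decrease the first coordinate of $p'-p$, which is impossible. So there are no connections, and the classes in $\Sigma$ lie on distinct orbits.

In case (2), \eqref{eq:hol} shows that at the given moment each map $\bY_j\to\bY_{j+1}$ with $j_0\le j<j_1$ is a translation by a multiple of $|y|$. So a connection joins the classes of $(i,j_0)$ and $(i,j_1)$. The same is then true for the initial weights, and two classes in $\Sigma$ lie on one orbit.
\end{proof}

\section{Prescribing sums of slopes}\label{sec:slopes}

The moves involve sums of the $s_{ij}$ and sums of their inverses. With two independent slopes these can be chosen separately.

\begin{lemma}\label{lem:slopes}
There is a constant $C\ge4$ with the following property. Let $k\ge1$ and $M\ge Ck$ be integers. Let $P,P'\in n^{-k}\Z$ lie between $M+Ck$ and $n^k$, with $P\equiv P'\equiv M\pmod D$. Then there are $s_1,\dots,s_M\in\Lambda$ with
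\[
\sum_\mu s_\mu=P,\qquad \sum_\mu s_\mu^{-1}=P'.
\]
\end{lemma}

\begin{proof}
Put $\ex(s)=(s-1,s^{-1}-1)$ for $s\in\Lambda$, and let $\Gamma\le A^2$ be the group generated by these vectors. Since $\ex(1)=0$, it suffices to write $(P-M,P'-M)$ as a sum of $O(k)$ vectors $\ex(s)$.

\emph{Step 1 (fractional parts).} The line $i\log n_1+j\log n_2=0$ has irrational slope. For each prime $p\mid n$, the $p$-adic valuation of $n_1^in_2^j$ is a non-zero rational linear form in $(i,j)$. It therefore has constant sign on a thin cone around one ray of that line. Choosing lattice points in this cone on both sides of the ray, we get $\lambda>1>\lambda'$ in $\Lambda$ whose valuations at each $p\mid n$ are non-zero and of the same sign.

Put $t_0=1$. Put $t_{i+1}=\lambda t_i$ if $t_i\le1$, and $t_{i+1}=\lambda't_i$ otherwise. Then $\lambda'<t_i\le\lambda$. Write $t_i=a_i/b_i$ in lowest terms. No cancellation occurs in the products, so $a_{i+1}/a_i$ and $b_{i+1}/b_i$ are bounded integers, and $n^k$ divides the integer $a_ib_i$ for some $i=O(k)$. As $a_i$ and $b_i$ are coprime, the class of $\ex(t_i)$ modulo $\Z^2$ generates
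\[
G_i=(b_i^{-1}\Z/\Z)\times(a_i^{-1}\Z/\Z).
\]
The index of $G_{i-1}$ in $G_i$ is bounded. By induction, each element of $G_i$ is the class of a sum of $O(i)$ vectors $\ex(t_{i'})$ with $i'\le i$. The inverses $t_{i'}^{-1}$ do the same with the two coordinates exchanged. Hence every element of $(n^{-k}\Z/\Z)^2$ is the class of a sum of $O(k)$ uniformly bounded vectors $\ex(s)$. In particular $\Gamma+\Z^2=A^2$.

\emph{Step 2 (integer vectors).} We have $n^2\ex(n)+n\ex(1/n)=(D,0)$, and $(0,D)$ is obtained symmetrically. So $A^2/\Gamma$ is a quotient of $\Z^2/D\Z^2$, which gives $DA^2\subset\Gamma$. Since $A^2/D\Z^2$ is a torsion group, each of the finitely many classes in $(\Gamma\cap\Z^2)/D\Z^2$ contains a sum of vectors $\ex(s)$. Fix one such sum in each class.

\emph{Step 3.} Let $(\alpha,\alpha')=(P-M,P'-M)\in\Gamma$, and let $C_1$ be a large integer. Expanding in base $n$, write $\lfloor\alpha\rfloor-C_1k$ as a sum of $O(k)$ powers $n^i$ with $0\le i\le k$, and subtract the corresponding vectors $\ex(n^i)$ from $(\alpha,\alpha')$. Do the same for $\alpha'$ with the vectors $\ex(n^{-i})$. What remains lies in $\Gamma\cap(n^{-k}\Z)^2$. Subtract a sum from Step 1 to make it integral, and then a sum from Step 2 to bring it into $D\Z^2$.

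Both coordinates are now $C_1k+O(k)$, with an implied constant independent of $C_1$. Fix $C_1$ so that they are non-negative. The remainder is then a sum of $O(k)$ copies of $(D,0)$ and $(0,D)$.
\end{proof}

\section{Counter machines as delay lines}\label{sec:delay}

\begin{example}
Let $q$ be small, and let a marker arrive once every $\nu$ rounds. Put $b=1-q^\nu$, and put $p=q^d$ when the next arrival is $d$ rounds away. In an ordinary round $p$ becomes $p/q$. At an arrival $p=1$, and it becomes $(p-b)/q=q^{\nu-1}$. Thus two linear maps store the integer $\nu$ indefinitely. Adding to $b$ a suitable multiple of $p$, a fixed number of rounds after an arrival, changes $\nu$.
\end{example}

We use two markers, and the two gaps between them hold the counters.

\subsection{Parameters}
Fix a negative power $\eta_0$ of $n$ with $\eta_0\equiv1\pmod{D^3}$. Let $H$ be the largest divisor of the integer $\eta_0^{-2}-1$ whose prime factors all divide $D$. Then $D^3\mid H$, and $H$ divides a power of $D$. Put
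\[
S=4H^3,\qquad \eta=\eta_0^{\,k}\ \text{ with }k\equiv1\ (\mathrm{mod}\ H),\qquad q=\eta^2,\qquad\gamma=1-q .
\]
We let $k\to\infty$, so that $\eta\to0$. All other parameters will be independent of $\eta$. We have $\gamma/(1-\eta_0^2)\equiv k\equiv1\pmod H$. Therefore $\gamma/H\in A$, and its class modulo $H$ is invertible and independent of $\eta$. Also $q\equiv1\pmod H$, and hence $q^S\equiv1\pmod{H^4}$.

\subsection{Rounds and tags}
Given the run on input $m$, divide the \emph{rounds} $r=0,1,2,\dots$ into consecutive blocks of lengths $l_k=2+SC_k$, $k\ge0$. The last round of block $k$ is an \emph{arrival}: of marker $1$ if $k$ is even, and of marker $2$ if $k$ is odd. Let $e_i(r)$ be the indicator of the arrivals of marker $i$, and let $e=e_1+e_2$. Put $p_i(r)=q^{r'-r}$, where $r'\ge r$ is the next arrival of marker $i$.

Let $j_k=S$ if $\iota(\vartheta_k)=-1$, and $j_k=0$ otherwise. In both cases $j_k\le l_k-2$. If $r$ has position $j\in\{0,\dots,l_k-1\}$ in block $k$, put
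\[
b(r)=\begin{cases}1-q^{\,l_k+l_{k+1}}&\text{if } j\le j_k,\\ 1-q^{\,l_{k+1}+l_{k+2}}&\text{if } j>j_k,\end{cases}
\qquad
a(r)=\bigl(\vartheta_k,\ k\bmod2,\ \min(j,S+1)\bigr).
\]
The \emph{tag} of the round is $\tau(r)=(a(r),e(r))$. It ranges over a finite set independent of $m$ and $\eta$. It determines $e_1(r)$ and $e_2(r)$. It also determines $a(r+1)$, because $C_k=0$ exactly when the arrival has position $1$. For a function $f$ of the round we write $f^+(r)=f(r+1)$.

\begin{lemma}\label{lem:delay}
\begin{enumerate}
\item $p_i=q\,p_i^++e_ib$ for $i=1,2$.
\item $b=b^++c\,p_i^+$, where the index $i$ and the number $c\in\{0,\pm q^2(q^S-1)\}$ are determined by the tag, and $c=0$ at arrivals.
\item $b\equiv4\gamma\pmod{H^2}$.
\item Every block begins at an even round. Once the machine has halted, $\tau(r)$, $b(r)$ and $p_i(r)$ depend only on $r$ modulo $4$, and not on $m$.
\end{enumerate}
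\end{lemma}

\begin{proof}
At the arrival which ends block $k$, the arriving marker has $p_i=1$ and $qp_i^+=q^{l_{k+1}+l_{k+2}}=1-b$. This gives (1).

The value of $b$ changes only after position $j_k$. At that position, the marker which ends block $k+1$ has $p_i^+=q^{l_k+l_{k+1}-2-j_k}$. Writing $\iota=\iota(\vartheta_k)$, we get
\[
b-b^+=q^{l_k+l_{k+1}}(q^{S\iota}-1)=q^{2+j_k}(q^{S\iota}-1)\,p_i^+=\iota\, q^2(q^S-1)\,p_i^+ ,
\]
which is (2).

For (3), the exponent of $q$ in $b$ is congruent to $4$ modulo $S$. So $b\equiv1-q^4=\gamma(1+q+q^2+q^3)\equiv4\gamma\pmod{H^2}$.

For (4), block $k$ begins at a round which differs from $2k$ by a multiple of $4$, and all blocks have length $2$ after halting.
\end{proof}

Put
\[
w=(w_0,w_1,w_2)=(b,p_1,p_2),\qquad \tilde w=(b,H^2p_1,H^2p_2).
\]
By (1) and (2), once the tag is given, $w$ is a linear function of $w^+$, and $qw^+$ is a linear function of $w$. In both cases the coefficients are fixed polynomials in $\Z[q]$. Moreover,
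\begin{equation}\label{eq:nearid}
\text{the matrix expressing $\tilde w$ in terms of $\tilde w^+$ is congruent to the identity modulo $H$.}
\end{equation}

\section{From delay lines to renormalization}\label{sec:channels}

Call an $A$-valued function $\alpha$ of $\eta$ \emph{moderate} if there is an integer $c$ such that $|\alpha|\le\eta^{-c}$ and $\eta^{-c}\alpha\in\Z$ for all our values of $\eta$. Moderate functions form a ring $\cA$. If all values of a moderate function are divisible in $A$ by a fixed integer, then the quotient is moderate. This section proves the following statement.

\begin{proposition}\label{prop:recurrence}
There are a constant $c_1>0$ and a square matrix $P$ with entries in $1+D\cA$ such that the following holds for every small enough $\eta$. All entries of $P$ are at least $c_1/\eta$. For each input $m$, the recurrence \eqref{eq:rec} holds for $t\ge11$, with non-zero vectors $v(t)$ of non-negative elements of $A$ and diagonal matrices $\mathsf d(t)$ of non-negative integers, and:
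\begin{enumerate}
\item $v(10)$ and $v(11)$ are computable from $m$, and the sum of the entries of $v(11)$ is congruent to $\ell$ modulo $D$;
\item the trace of $\mathsf d(t)$ is positive, is independent of $m$, and has period $5$ in $t$;
\item if the machine does not halt, all entries of $v(t)$ and all diagonal entries of $\mathsf d(t)$ are positive;
\item if it halts, there is an even $T\ge12$ such that $v(t)$ is positive for $t<T$ and $v(T)$ has a zero entry;
\item for any two halting inputs, the vectors $v(t)$ agree for all large $t$.
\end{enumerate}
\end{proposition}

We construct the coordinates of $v$ first, and find $P$ afterwards. One family of coordinates will make $P$ positive. A second family will give the congruence.

\subsection{Signals and channels}
Let $\chi_\tau$ and $\chi_a$ be the indicators of the rounds with $\tau(r)=\tau$ and with $a(r)=a$. A \emph{form} is a linear combination of the \emph{basic forms} $\chi_\tau w_\alpha^+$. Here and below, coefficients may depend on $\eta$ but never on $m$. The product of $w_\alpha$ with a function of the tag is a form, and so is $(\chi_aw_\alpha)^+$.

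Each round takes five units of time. For a function $f$ of the round and an integer $j$, let $[f]_j$ be the function of the time $t\ge9$ which equals $f(r)$ at $t=5r+j$ and vanishes at other times. We call $5r+j$ \emph{phase $j$} of round $r$. Note that $[f]_j=[f^+]_{j+5}$ for $j\le4$. Define
\[
(Ru)(t)=u(t-1)-q\,u(t+1),\qquad\text{so that}\qquad R[f]_j=[f]_{j+1}-q[f]_{j-1}.
\]

A \emph{signal} is a linear combination of the functions $[\chi_\tau w_\alpha^+]_j$ with $2\le j\le7$. It has \emph{size} at most $x$ if it can be written with coefficients of absolute value at most $x$. Let $\cW$ be the $\cA$-module spanned by the signals $[\chi_\tau\tilde w_\alpha^+]_j$ with $2\le j\le7$.

\begin{definition}
A \emph{channel} is a triple $(u,d,z)$ such that $u,z\in\cW$, the \emph{digits} $d(t)$ are non-negative integers, and
\[
Ru=d\,z
\]
for every input $m$ and all $t\ge10$.
\end{definition}

If each $z$ in a finite list of channels is a linear combination of the $u$ in the list, then the vector with coordinates $\eta^tu(t)$ solves a recurrence of the form \eqref{eq:rec}.

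Write $\hat f=\sum_{j=0}^4[f]_j$. All our channels are built around the signal $\beta=\hat b$. With $b^*=b-qb^+$, the signal $B=R\beta$ equals $\gamma b$ at phases $1,2,3$ and $b^*$ at phases $4,5$. Equivalently,
\begin{equation}\label{eq:B}
B=\gamma\beta+q[b-b^+]_4+[b-b^+]_5 .
\end{equation}
By Lemma \ref{lem:delay}(2), $B-\gamma\beta$ has size $O(q)$ and lies in $H^2\cW$. Unless stated otherwise, implied constants depend only on $n$, $H$ and the machine.

The tag of a round enters the signals only at phases $2,\dots,7$. At phase $1$ it has to come from the digits, and the markers make this possible. Put $p=p_1+p_2$ and
\[
\mu_{(a,1)}=\gamma\bigl([\chi_ap]_0+[\chi_ap^+]_2\bigr),\qquad \mu_{(a,0)}=\gamma[\chi_ab]_0-\mu_{(a,1)} .
\]
These are signals of size $O(1)$. Since $p-qp^+=eb$, for each tag $\tau$ we have
\begin{equation}\label{eq:mu}
R\mu_\tau=\gamma[\chi_\tau b]_1+[\,\cdot\,]_3+[\,\cdot\,]_4 .
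\end{equation}
Here and in \S\ref{sec:first}, a dot stands for a form whose coefficients lie in $\cA$ and are $O(1)$.

\subsection{The first family: positivity}\label{sec:first}
Let $\eps=H^4n^{-a_0}$ be small, where $a_0$ is a large integer. Put
\[
\Delta=Hn^{8a_0},\qquad\theta=\gamma/\Delta .
\]
Then $\Delta\eps$ and $\Delta\eps^8$ are integers. Also $\theta\in\cA$, and its class modulo $H$ is invertible and independent of $\eta$.

The \emph{first family} consists of the following channels, for all tags $\tau$, all $\alpha\in\{0,1,2\}$ and all signs $\sigma,\sigma'$. We abbreviate $f=\chi_\tau w_\alpha^+$.

\smallskip
\emph{Type 0.} $u=\beta$, $d=\Delta$ and $\Delta z=B$.

\smallskip
\emph{Type 1.}
\[
u=\beta+\sigma\eps[\chi_\tau b^*]_3,\qquad d=\Delta(1+\sigma\eps[\chi_\tau]_4),\qquad \Delta z=B-\sigma\eps q[\chi_\tau b^*]_2 .
\]
The equation $Ru=dz$ holds because $B=b^*$ at phase $4$.

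\smallskip
\emph{Type 2.} For $3\le j\le6$,
\[
u=\beta+\sigma\eps^{10-j}[f]_j,\qquad d=\Delta,\qquad\Delta z=B+\sigma\eps^{10-j}\bigl([f]_{j+1}-q[f]_{j-1}\bigr).
\]

\emph{Type 3.}
\begin{gather*}
u=\beta+\sigma'\eps^2[w_\alpha^+]_7+\sigma\eps\bigl[\chi_\tau(\gamma b^++\sigma'\eps^2w_\alpha^+)\bigr]_7,\\
d=\Delta(1+\sigma\eps[\chi_\tau]_8),\qquad \Delta z=B+\sigma'\eps^2[w_\alpha]_3+q\eps[\,\cdot\,]_6 .
\end{gather*}
Indeed, at phase $8$ we have $Ru=(1+\sigma\eps\chi_\tau)(\gamma b^++\sigma'\eps^2w_\alpha^+)$, and $[w_\alpha^+]_8=[w_\alpha]_3$.

\smallskip
\emph{Type 4.} Let $h$ be the $\Z[q]$-linear combination of $w_0,w_1,w_2$ which expresses $qw_\alpha^+$ in the rounds with tag $\tau$. Thus $\chi_\tau h=qf$. Put
\begin{gather*}
u=\beta+\sigma\eps^8\mu_\tau+\sigma'\eps^8[h]_0-\sigma\sigma'\eps^{16}[f]_2,\\
d=\Delta(1+\sigma\eps^8[\chi_\tau]_1),\qquad\Delta z=B+\sigma'\eps^8[h^+]_6+\eps^8\bigl([\,\cdot\,]_3+[\,\cdot\,]_4\bigr).
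\end{gather*}
Indeed, by \eqref{eq:mu}, at phase $1$ we have $Ru=(1+\sigma\eps^8\chi_\tau)(\gamma b+\sigma'\eps^8h)$, and $[h]_1=[h^+]_6$.

\smallskip
In Types 3 and 4, the dotted terms sit at times where $d=\Delta$, and they are just the remaining terms of $Ru$. For small $\eps$ and $\eta$, every $u$ and every $d$ in this family is positive. Since $H^4\mid\eps$, we have $u\in\cW$ and $\Delta z-\gamma\beta\in H^2\cW$. Hence
\begin{equation}\label{eq:firstcong}
z\in\theta\beta+H\cW .
\end{equation}

Let $N_0$ be the number of channels in the family. By the symmetry in the signs, the $u$ add up to $N_0\beta$ and the $d$ add up to $N_0\Delta$. If instead we add the $u$ over the signs with coefficients $\sigma$ in Types 1 and 2, and with coefficients $\sigma\sigma'$ in Types 3 and 4, we obtain
\begin{equation}\label{eq:read}
2\eps[\chi_\tau b^*]_3,\qquad 2\eps^{10-j}[f]_j\quad(3\le j\le6),\qquad4\eps^3[f]_7,\qquad-4\eps^{16}[f]_2 .
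\end{equation}
So there is a fixed power $H_1$ of $H$ such that $H_1\cW$ lies in the $\cA$-span of the $u$ of the first family. Put $H_2=HH_1$.

Call $z\in\cW$ \emph{interior} if there is a constant $x>0$ with the following property. For every $z'\in\cW$ of size at most $x$, the signal $z+z'$ is a combination of the $u$ of the first family with coefficients in $H_2^{-1}\cA$ which are non-negative for small $\eta$.

\begin{lemma}\label{lem:interior}
If $\eps$ is small enough, every $z$ of the first family is interior. Moreover, there is then a constant $c_0>0$ such that $\lambda\gamma\beta+z'$ is interior whenever $\lambda\in A$ is a positive constant and $z'\in\cW$ has size at most $c_0\lambda$ for small $\eta$.
\end{lemma}

\begin{proof}
Let $\pi_0\le1/N_0$ be a power of $n$. It does not depend on $\eps$. The identity $\beta=(1-N_0\pi_0)\beta+\pi_0\sum u$ writes $\beta$ as a combination of the first family with all coefficients at least $\pi_0$. By \eqref{eq:read}, an element of $\cW$ of size $x$ is a combination with coefficients in $H_1^{-1}\cA$ which are $O(\eps^{-16}x)$. This proves the second assertion.

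For the first assertion, it suffices to write $\Delta z-\gamma\beta$ as a combination with coefficients in $H_1^{-1}\cA$ which are $O(\eps)+O(\eps^{-16}q)$. The terms of size $O(q)$, which include $B-\gamma\beta$, are covered by the previous paragraph. The remaining terms are the following.
\begin{itemize}
\item In Type 2, the term $\eps^{10-j}[f]_{j+1}$ is $O(\eps)$ times a signal in \eqref{eq:read}.
\item In Type 3, we have $b=b^*+qb^+$ and $p_i=e_ib^*+q(p_i^++e_ib^+)$. So, up to size $O(q)$, the term $\eps^2[w_\alpha]_3$ is a sum of signals $\eps^2[\chi_\tau b^*]_3$. Each is $\eps/2$ times the first signal in \eqref{eq:read}.
\item In Type 4, the terms have size $O(\eps^8)$ and sit at phases $3$, $4$ and $6$. At these phases \eqref{eq:read} provides every basic form with a coefficient at least $\eps^7$.\qedhere
\end{itemize}
\end{proof}

We fix such an $\eps$, and the corresponding $c_0$.

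\subsection{The second family: congruences}
Let $f_0(t)\in\{0,\dots,4\}$ be the residue of $t$ modulo $5$. We attach a channel to each of the following triples $(f,\psi,\psi')$.

\smallskip
\emph{Type 5.} Here $f$ is $f_0$ or $f_0+[\chi_\tau]_j$ with $2\le j\le7$; $\psi$ is $b$ or $b+D\tilde w_\alpha$; and $\psi'=0$.

\emph{Type 6.} Here $f=f_0$, $\psi=b$ and $\psi'=\tilde w_\alpha$.
\smallskip

Let $\delta(t)=f(t-1)-f(t+1)$. For $f_0$ this is $-2$ at phases $1,2,3$ and $3$ at phases $4,5$. In all cases its values lie in $I=\{-3,-2,-1,2,3,4\}$, so they divide $12$. The digits of the channel are
\[
d=d_0+\delta,
\]
where $d_0$ is a large multiple of the integer $12H$. The integer $Q=\prod_{i\in I}(1+d_0/i)$ satisfies $Q\equiv1\pmod H$, and every value of $d$ divides $12Q$.

We find two signals $Y$ and $U$ for which $RY/d$ and $RU/d$ are signals. The first will determine the size of the channel, and the second its class modulo $H$.

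\smallskip
\emph{The signal $Y$.} If $f=f_0$ or $3\le j\le6$, take $Y=\beta$. Otherwise take
\[
Y=\beta-\frac{\mu_\tau}{d_0-2}\quad(j=2),\qquad Y=\beta+\frac{\gamma[\chi_\tau b^+]_7}{d_0-2}\quad(j=7).
\]
The digit involves the tag only at phases $j\pm1$. At those of them which lie between $2$ and $7$, dividing $RY$ by $d$ gives a form. The other two cases are phase $1$ for $j=2$, where $d=d_0-2-\chi_\tau$, and phase $8$ for $j=7$, where $d=d_0-2+\chi_\tau$. There $RY/d=B/(d_0-2)$ by the choice of $Y$. So $RY/d$ is a signal. It differs from $\gamma\beta/d_0$ by a signal of size $O(d_0^{-2})+O(q)$, and $Y-\beta$ has size $O(1/d_0)$.

Let $Z\in[1,n)$ be the product of $H^3d_0\prod_{i\in I}(d_0+i)^2$ with a power of $n$. Then $ZY$ and $Z\,RY/d$ lie in $H\cW$, and $Z/d_0\in A$.

\smallskip
\emph{The signal $U$.} We choose a function $\varphi$ of the time such that
\begin{equation}\label{eq:phi}
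\varphi(t-1)-q\,\varphi(t+1)=d(t)\qquad\text{at phases }1,2,3 .
\end{equation}
If $f=f_0$ or $j\le4$, put $\varphi=f$ at phases $0,1$ and solve \eqref{eq:phi} forwards. Then $\varphi$ is a function of $\tau(r)$ at phases $2,3,4$ of round $r$. If $j\ge5$, put $\varphi=f$ at phases $3,4$ and solve backwards. Then $\varphi$ is a function of $\tau(r)$ at phases $5,6,7$ of round $r$. In both cases the values of $\varphi$ are moderate, and $q^2\varphi$ stays bounded as $\eta\to0$. Also $\varphi\equiv f\pmod H$, because $q\equiv1$ and $d\equiv\delta$.

Put $U=\varphi\hat\psi+\hat\psi'\in\cW$. At phases $1,2,3$ we have $RU-d\hat\psi=\gamma\hat\psi'$. This vanishes in Type 5, and in Type 6 the digit depends only on the phase. At phases $4$ and $5$ the digit is a function of the tag, and $RU-d\hat\psi$ is a form. By \eqref{eq:nearid}, its coefficients with respect to $\tilde w^+$ are divisible by $H$. Dividing by $d$, we obtain
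\[
Q\,RU/d\in Q\hat\psi+\tfrac{H}{12}\cW\subset\hat\psi+D^2\cW .
\]

\smallskip
\emph{The channel.} We set
\[
u=ZY+q^3\theta Q\,U,\qquad z=Ru/d .
\]
The contributions of $U$ to $u$ and $z$ have size tending to $0$ with $\eta$. Fix $d_0$ large. Then for small $\eta$ the signal $u$ is positive and of bounded size, and $z$ is interior, by Lemma \ref{lem:interior} with $\lambda=Z/d_0$. Moreover,
\begin{equation}\label{eq:secondcong}
u\in\theta(f\hat\psi+\hat\psi')+H\cW,\qquad z\in\theta\hat\psi+D^2\cW .
\end{equation}

\smallskip
\emph{Type 7.} Two more channels record halting. Let $(u^\circ,d^\circ,z^\circ)$ be the channel of Type 5 with $f=f_0$ and $\psi=b$. Let $\omega(r)=1$ if the state in $a(r)$ is $\vartheta_\infty$, and $\omega(r)=0$ otherwise. Put $\Omega=\hat\omega$ and
\[
u^\pm=(1\pm\Omega)u^\circ,\qquad f^\pm=(1\pm\Omega)f_0,\qquad d^\pm(t)=\bigl(1\pm\Omega(t-1)\bigr)d_0+f^\pm(t-1)-f^\pm(t+1).
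\]
Then $u^\pm\in\cW$ and $d^++d^-=2d^\circ$.

Whenever $\Omega(t-1)=\Omega(t+1)$, we have $d^\pm=(1\pm\Omega)d^\circ$ and $Ru^\pm=d^\pm z^\circ$. At these times put $z^\pm=z^\circ$. The only other times are phases $4$ and $5$ of the round in which $\omega^+\ne\omega$, and this round is recognized by its tag. There $d^\pm=d_0+\delta^\pm$ with $\delta^\pm\in\{2,3,4\}\subset I$, and we put $z^\pm=Ru^\pm/d^\pm$.

At these two times $R((1\pm\Omega)\beta)$ differs from $B$ by a form with coefficients $O(q)$, and $R((1\pm\Omega)U)$ is a form congruent to $d^\pm\beta$ modulo $H$. So the estimates above still apply. They show that $z^\pm$ is interior and lies in $\theta\beta+D^2\cW$.

\subsection{The matrix $P$}
Let $\cU\subset\cW$ be the $\cA$-span of the $u$ of all channels of Types 0--7.

\begin{lemma}\label{lem:cong}
Every channel satisfies $z\in\theta\beta+D\cU$.
\end{lemma}

\begin{proof}
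Recall that $\theta$ is invertible modulo $H$. Take differences of the signals $u$ in \eqref{eq:secondcong}. Types 5 and 6 show that
\[
D\,[\chi_\tau]_j\,\hat{\tilde w}_\alpha\quad(2\le j\le7)\qquad\text{and}\qquad\hat{\tilde w}_\alpha
\]
lie in $\cU+H\cW$. By \eqref{eq:nearid}, $[\chi_\tau]_j\hat{\tilde w}_\alpha$ is congruent to the generator $[\chi_\tau\tilde w^+_\alpha]_j$ modulo $H\cW$. Hence $D\cW\subset\cU+D^2\cW$. Iterating gives $D\cW\subset\cU+D^k\cW$ for all $k$. Since $H_1\cW\subset\cU$ and $H_1$ divides a power of $D$, we conclude that $D\cW\subset\cU$.

It follows that $\hat{\tilde w}_\alpha\in\cU$, so that $\hat\psi\in\beta+D\cU$. It also follows that $H\cW\subset D^2\cW\subset D\cU$. Now apply \eqref{eq:firstcong}, \eqref{eq:secondcong} and the corresponding statement for Type 7.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:recurrence}]
Let $\theta_0$ be a positive integer with $\theta\equiv\theta_0\pmod D$. List every channel $D$ times, and list the channel of Type 0 a further $\theta_0$ times. Call the list $(u^i,d^i,z^i)$, $1\le i\le N$. Then
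\begin{equation}\label{eq:sum}
\sum_ju^j\in\theta\beta+D\cU .
\end{equation}

We solve $z^i=\sum_jK_{ij}u^j$ in two ways. By Lemma \ref{lem:cong} and \eqref{eq:sum}, there is a solution $K'$ with entries in $1+D\cA$. On the other hand, every $z^i$ is interior and every $u^j$ has bounded size. So if $\pi$ is a small enough power of $n$, then $z^i-\pi\sum_ju^j$ is a non-negative combination of the first family. This gives a solution $K''$ with entries in $H_2^{-1}\cA$, all at least $\pi$ for small $\eta$.

Choose a fixed positive integer $c$ such that $\eta^c\equiv1\pmod{DH_2}$ and $\eta^cK'\to0$. The matrix
\[
K=\eta^cK'+(1-\eta^c)K''
\]
is again a solution. Its entries lie in $1+D\cA$ and are at least $\pi/2$ for small $\eta$. Put
\[
P=K/\eta,\qquad \mathsf d(t)=\operatorname{diag}\bigl(d^i(t)\bigr),\qquad v^i(t)=\frac{\varrho}{4H}\,\eta^tu^i(t),
\]
where $\varrho$ is a positive integer. As $\eta\equiv1\pmod D$, the entries of $P$ lie in $1+D\cA$. The equations $Ru^i=d^iz^i$ now give \eqref{eq:rec}.

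By Lemma \ref{lem:delay}(3), all values of elements of $\cW$ lie in $4HA$, so $v^i(t)\in A$. By the same lemma and \eqref{eq:sum},
\[
\sum_iv^i(11)\equiv\varrho\,\theta\,\gamma/H\pmod D .
\]
The factor $\theta\gamma/H$ is invertible modulo $D$, so we can choose $\varrho$, independently of $m$, to make this congruent to $\ell$. The vectors $v(10)$ and $v(11)$ are determined by the first few steps of the run. This proves (1).

The digits of the first family have constant sum. Those of Types 5 and 6 have a sum which depends only on the phase, because $\sum_\tau\chi_\tau=1$. Since also $d^++d^-=2d^\circ$, we get (2).

All $u^i$ and $d^i$ are positive, except that $u^-$ and $d^-$ vanish after halting. This proves (3). If $r_0$ is the first round with $\omega(r_0)=1$, then $u^-$ first vanishes at $T=5r_0$. The round $r_0$ begins a block with index at least $2$, so it is even and at least $4$. This proves (4). Finally, (5) follows from Lemma \ref{lem:delay}(4).
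\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $P$ be the $N\times N$ matrix of Proposition \ref{prop:recurrence}.

\smallskip
\emph{Step 1 (the diagram).} The entries of $P$ are moderate, so they lie in $n^{-k}\Z$ and are at most $n^k$, for some $k=O(\log(1/\eta))$. Let $C$ be the constant of Lemma \ref{lem:slopes}, and choose an integer $M\equiv1\pmod D$ between $Ck$ and $Ck+D$. The entries of $P$ are at least $c_1/\eta$, which exceeds $M+Ck$ for small $\eta$. We fix such an $\eta$ once and for all.

For $1\le a,a'\le N$, Lemma \ref{lem:slopes} gives a sequence $(s^{aa'}_\mu)_{\mu\in\Z/M\Z}$ in $\Lambda$ with
\[
\sum_\mu s^{aa'}_\mu=P_{aa'},\qquad\sum_\mu\bigl(s^{aa'}_\mu\bigr)^{-1}=P_{a'a}.
\]
Take $L=NM$. For $0\le\mu,\nu<M$, say that row $j=(a-1)M+\mu$ has \emph{label} $a$ and that column $i=(a'-1)M+\nu$ has label $a'$. Put $s_{ij}=s^{aa'}_{\mu+\nu}$.

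We use weights which depend only on the label, and regard them as vectors $x,y\in A^N$. Then $c_j=(Py)_a$ for a row with label $a$, and $c'_i=(Px)_{a'}$ for a column with label $a'$.

\smallskip
\emph{Step 2 (the elements $g_m$).} For the input $m$, take $(x,y)=(v(10),v(11))$. These weights are positive, and $|y|=M\sum_av^a(11)\equiv\ell\pmod D$. Let $g_m\in T_\ell(n_1,n_2)$ be the conjugate of $g_{x,y}$ by the map of Lemma \ref{lem:length}. It is computable from $m$.

The recurrence \eqref{eq:rec} describes an expansion of $(x,y)$. For odd $t\ge11$, each row with label $a$ is moved $\mathsf d(t)_{aa}$ times, which replaces $v(t-1)$ by $v(t+1)$. For even $t$ the same is done with the columns. The stage $t$ has $M\operatorname{tr}\mathsf d(t)$ moves. By Proposition \ref{prop:recurrence}(2), the type of the expansion is periodic and independent of $m$.

Proposition \ref{prop:renorm}(1) now gives assertion (1) of the theorem. Propositions \ref{prop:recurrence}(5) and \ref{prop:renorm}(2) give assertion (2).

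\smallskip
\emph{Step 3 (counting singular orbits).} If the machine does not halt on $m$, then $g_m$ has exactly $|\Sigma|$ singular orbits, by Propositions \ref{prop:recurrence}(3) and \ref{prop:singular}(1).

Suppose that it halts. Let $T$ be as in Proposition \ref{prop:recurrence}(4), and let $a$ be a label with $v^a(T)=0$. The expansion reaches the weights $(v(T-2),v(T-1))$ through positive weights. At that moment \eqref{eq:rec} shows that $x_j\in c_j\Z$ for each of the $M$ consecutive rows with label $a$.

Write $s_\mu=s_\mu^{a1}$. This sequence is not constant, since $P_{a1}P_{1a}>M^2$. As it is periodic, the numbers
\[
\kappa(\mu)=s_\mu s_{\mu-2}/s_{\mu-1}^2,\qquad\mu\in\Z/M\Z,
\]
are not all equal to $1$. Their product is $1$, so $\kappa(\mu_1),\kappa(\mu_2)\ne1$ for two distinct residues $\mu_1,\mu_2$.

Since $M\ge4$, we can choose $\nu\in\{1,\dots,M-1\}$ different from $\mu_1$ and $\mu_2$. For $1\le\mu<M$, the point $p=(\nu,(a-1)M+\mu)$ has $\kappa_p=\kappa(\mu+\nu)$, and $\mu+\nu$ runs through all residues except $\nu$. So two of these points belong to $\Sigma$. By Proposition \ref{prop:singular}(2), $g_m$ has fewer than $|\Sigma|$ singular orbits.

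Assertion (3) of the theorem follows from Lemma \ref{lem:jumps}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDR} N. Barker, A. J. Duncan and D. M. Robertson, \emph{The power conjugacy problem in Higman--Thompson groups}, Internat. J. Algebra Comput. 26 (2016).

\bibitem{BB} J. Belk and C. Bleak, \emph{Some undecidability results for asynchronous transducers and the Brin--Thompson group $2V$}, Trans. Amer. Math. Soc. 369 (2017), 3157--3172.

\bibitem{BHM} J. Belk, J. Hyde and J. T. Moore, \emph{A piecewise linear homeomorphism of the circle which is periodic under renormalization}, arXiv:2211.05825.

\bibitem{BM} J. Belk and F. Matucci, \emph{Conjugacy and dynamics in Thompson's groups}, Geom. Dedicata 169 (2014), 239--261.

\bibitem{BS} R. Bieri and R. Strebel, \emph{On groups of PL-homeomorphisms of the real line}, Math. Surveys Monogr. 215, Amer. Math. Soc., 2016.

\bibitem{BMV} J. Burillo, F. Matucci and E. Ventura, \emph{The conjugacy problem in extensions of Thompson's group $F$}, Israel J. Math. 216 (2016).

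\bibitem{Calegari} D. Calegari, \emph{Denominator bounds in Thompson-like groups and flows}, Groups Geom. Dyn. 1 (2007), 101--109.

\bibitem{DPU} D. Davis, I. Pasquinelli and C. Ulcigrai, \emph{Cutting sequences on Bouw--M\"oller surfaces: an $\mathcal S$-adic characterization}, arXiv:1509.03905.

\bibitem{DFG} E. Duryev, C. Fougeron and S. Ghazouani, \emph{Dilation surfaces and their Veech groups}, J. Mod. Dyn. 14 (2019).

\bibitem{GS} \'E. Ghys and V. Sergiescu, \emph{Sur un groupe remarquable de diff\'eomorphismes du cercle}, Comment. Math. Helv. 62 (1987), 185--239.

\bibitem{GubaSapir} V. Guba and M. Sapir, \emph{Diagram groups}, Mem. Amer. Math. Soc. 130 (1997).

\bibitem{Herman} M. Herman, \emph{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES 49 (1979), 5--233.

\bibitem{Higman} G. Higman, \emph{Finitely presented infinite simple groups}, Notes on Pure Mathematics 8, Australian National University, 1974.

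\bibitem{KM} M. Kassabov and F. Matucci, \emph{The simultaneous conjugacy problem in groups of piecewise linear functions}, Groups Geom. Dyn. 6 (2012).

\bibitem{KCG} P. Koiran, M. Cosnard and M. Garzon, \emph{Computability with low-dimensional dynamical systems}, Theoret. Comput. Sci. 132 (1994), 113--128.

\bibitem{Liousse} I. Liousse, \emph{Rotation numbers in Thompson--Stein groups and applications}, Geom. Dedicata 131 (2008), 49--71.

\bibitem{Minakawa} H. Minakawa, \emph{Classification of exotic circles of $PL_+(S^1)$}, Hokkaido Math. J. 26 (1997).

\bibitem{Minsky} M. Minsky, \emph{Computation: finite and infinite machines}, Prentice-Hall, 1967.

\bibitem{ORSS} S. Ostlund, D. Rand, J. Sethna and E. Siggia, \emph{Universal properties of the transition from quasi-periodicity to chaos in dissipative systems}, Physica D 8 (1983), 303--342.

\bibitem{Penner} R. C. Penner, \emph{A construction of pseudo-Anosov homeomorphisms}, Trans. Amer. Math. Soc. 310 (1988), 179--197.

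\bibitem{Salo1} V. Salo, \emph{Conjugacy of reversible cellular automata and one-head machines}, arXiv:2011.07827.

\bibitem{Salo2} V. Salo, \emph{Conjugacy problems in higher-dimensional Thompson groups}, arXiv:2610.11124.

\bibitem{Scott} E. A. Scott, \emph{A finitely presented simple group with unsolvable conjugacy problem}, J. Algebra 90 (1984), 333--353.

\bibitem{Stein} M. Stein, \emph{Groups of piecewise linear homeomorphisms}, Trans. Amer. Math. Soc. 332 (1992), 477--514.

\bibitem{Thurston} W. P. Thurston, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. 19 (1988), 417--431.

\bibitem{Veech} W. A. Veech, \emph{Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards}, Invent. Math. 97 (1989), 553--583.

\end{thebibliography}

\end{document}
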